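\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{\overline{D}}
\newcommand{\ST}{\mathcal{ST}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
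\newcommand{\CC}{\mathbb{C}}
\newcommand{\rC}{\widetilde{C}}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Part}{Part}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\title{The universal space of string topology operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all chain-level operations on the free loop spaces of oriented $d$-manifolds, $d\ge 3$, that are natural for open embeddings.
Over any commutative ring they form the chain complex, with explicit coefficients, of a compactified moduli space of chord diagrams, and each diagram acts by a Thom collapse.
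We then show that the resulting algebraic structure on the integral chains of the loop space detects smooth structures.
Closed simply connected manifolds of even dimension at least six have equivalent structures exactly when they are diffeomorphic.
In dimension four this happens exactly when they are homeomorphic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be an oriented smooth manifold of dimension $d$, with free loop space $LM$.
By cutting and reconnecting loops where they meet, Chas and Sullivan \cite{CS,CS2} found operations on the homology of $LM$, beginning with the loop product
\[ H_i(LM)\otimes H_j(LM)\longrightarrow H_{i+j-d}(LM).\]
Cohen and Jones \cite{CJ} expressed this product as a Thom collapse.
Cohen and Godin \cite{CG} attached such an operation to each Sullivan chord diagram, and Godin \cite{Go} attached one to each homology class of the moduli space of Riemann surfaces.

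Sullivan \cite{Su} proposed that these operations should exist on chains, and that the space parametrizing them should be compactified.
Poirier and Rounds \cite{PR} built chain-level operations from the cells of a compact space of string diagrams, and proved compatibility with gluing for classes of degree zero.
Drummond-Cole, Poirier and Rounds \cite{DPR} enlarged this space, and set the goal of describing the \emph{universal} space of string topology operations.
More recently Bianchi \cite{Bi} constructed a homotopy coherent action of the uncompactified moduli spaces of graph cobordisms.
That action is homotopy invariant. By a theorem of Naef \cite{Na} it therefore cannot include the coproduct of Sullivan and Goresky--Hingston \cite{GH}.

These works construct operations, and leave open how many more there are.
Completeness theorems are known on the algebraic side.
Sullivan diagrams act on the Hochschild complex of a symmetric Frobenius algebra \cite{TZ,WW}, and Wahl \cite{Wa} proved that they give all of its formal operations.
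Klamt \cite{Kl} constructed further operations for commutative Frobenius algebras from a complex of looped diagrams.
These results reach $LM$ through rational models of simply connected manifolds.

A second question is how much the operations know about $M$.
The loop product is a homotopy invariant \cite{CKS}.
The coproduct is not, but it is a simple homotopy invariant \cite{NS,KP}, so it cannot separate homeomorphic manifolds.
As far as we know, it has been open whether string topology can detect a smooth structure.

We address both questions, starting from one observation.
The product, the coproduct and the operations of chord diagrams do not require $M$ to be closed, and they commute with open embeddings.
We take this as the definition of an operation.
Thus, for a commutative ring $R$, let $\Nat(k,\ell)$ be the complex of all transformations
\[ C_*(LM;R)^{\otimes k}\longrightarrow C_*(LM;R)^{\otimes \ell}\]
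that are natural, up to coherent homotopy, on the topological category of oriented $d$-manifolds and open embeddings.

Let $X$ be a disjoint union of $k$ circles.
A \emph{diagram} on $X$ is an equivalence relation $P$ generated by finitely many chords, and its \emph{rank} is the least number of chords needed.
The diagrams of rank at most $r$ form a finite CW complex $\Db_r(X)$, which compactifies the space of ordinary chord diagrams with $r$ chords.
Let $\Db(X)$ be the union of these complexes.
It carries a system of coefficients $\cA$, whose value at a diagram of rank $r$ is
\[ \cA(P)\simeq C^*\Big(\Map\big(X/P,BSO(d)\big);\ C_*\big(L(X/P)\big)^{\otimes \ell}\Big)[-rd].\]
A coefficient consists of a characteristic cochain for bundles over the graph $X/P$, together with a family of $\ell$ output loops in that graph.
When a cycle of chords collapses, the coefficient is multiplied by the Euler class.

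\begin{thmA}
Let $d\ge 3$ and let $R$ be any commutative ring.
For all $k,\ell\ge 0$, the Thom collapse maps of diagrams define a quasi-isomorphism
\[ \ST: C_*\big(\Db(X);\cA\big)\longrightarrow \Nat(k,\ell).\]
\end{thmA}

Natural transformations compose.
So these complexes form a homotopy coherent prop, this prop acts on $C_*(LM;R)$ for every $M$, and every natural action of a prop factors through it.
The theorem holds equally for any tangential structure, and with arbitrary graphs in place of circles (Theorem \ref{main}).

We call $C_*(LM;\ZZ)$, with this action, the \emph{string topology algebra} of $M$.
Let $bP_{d+1}$ be the group of homotopy $d$-spheres that bound parallelizable manifolds.
For $d\ge5$ it is finite, and it is trivial when $d$ is even \cite{KM}.

\begin{thmB}
Let $M$ and $M'$ be closed, simply connected, oriented smooth manifolds of dimension $d$.
\begin{enumerate}
\item Let $d\ge 5$. If their string topology algebras are equivalent, then there is an oriented diffeomorphism $M\cong M'\#\Sigma$ with $\Sigma\in bP_{d+1}$. In particular, for even $d$ the string topology algebra is a complete invariant of oriented diffeomorphism type.
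\item Let $d=4$. Then $M$ and $M'$ are homeomorphic if and only if their string topology algebras are equivalent for some choice of orientations.
\end{enumerate}
\end{thmB}

For example, string topology distinguishes the exotic $8$-sphere from $S^8$, although the two are homeomorphic and have isomorphic tangent bundles.

The paper is arranged as follows.
In Section 1 we define natural operations, the space $\Db(X)$ and its coefficients.
In Section 2 we construct $\ST$ and relate it to string diagrams.

In Section 3 we prove Theorem A.
A natural operation is determined by its values on handlebodies.
The problem then becomes one about curves in a fixed handlebody in which each self-intersection is declared to be either real or virtual, and we solve it by M\"obius inversion and general position.

In Section 4 we bound the number of chords in an operation of given degree.
We also show that for framed manifolds the rational homology of the space of operations is a direct sum over the strata of $\Db(X)$.

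In Section 5 we prove Theorem B.

Some limits of these results should be stated.
Our diagrams carry no ribbon structure.
The slide-equivalence classes of \cite{PR}, which are a model for the harmonic compactification, map to $\Db(X)$, but we do not claim that their untwisted chains act.
The prop structure on our complexes is transported along $\ST$ and is not strict.
The unit of the loop product is not natural for embeddings, and so it is not among our operations.
The proof of Theorem B uses operations on constant loops, including cap products with characteristic cochains of $TM$.
Some smooth input is unavoidable, since an operation natural for topological embeddings is invariant under homeomorphisms.
In odd dimensions we do not decide whether $bP_{d+1}$ is detected.

Several ideas are borrowed.
Stratifying a mapping space by self-intersections is Vassiliev's method \cite{Va}.
Our M\"obius inversion is a version of the sum over subdiagrams that Goussarov, Polyak and Viro use for virtual knots \cite{GPV}.
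The cubes of punctured graphs come from manifold calculus \cite{GW}.
The closest predecessor of Theorem B(1) is the work of Krannich, Kupers and Mezher \cite{KKM}.
Building on \cite{NS}, they recover Atiyah duality from the spaces of embeddings of at most two discs, use it to detect exotic spheres, and sketch the resulting link with normal invariants.
We show, using theorems of Mandell \cite{M1,M2}, that the string topology algebra determines those spaces after completion at each prime, and we carry out their duality argument $p$-adically.
Theorem B(2) combines our reduction to handlebodies with a theorem of Knudsen and Kupers \cite{KK}.

\section{The space of diagrams}

Throughout, $d\ge 3$ and $R$ is a commutative ring.
We write $\cS$ for the $\infty$-category of spaces, $\cD(R)$ for the derived $\infty$-category of $R$, and $C_*$ for singular chains with coefficients in $R$.
Limits and colimits are homotopy limits and colimits, and $K^A$ denotes $\Map(A,K)$.
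A complex is \emph{$c$-connective} if its homology vanishes below degree $c$.
A \emph{graph} is a finite CW complex of dimension at most one.
Unless we say otherwise, manifolds are smooth, $d$-dimensional and without boundary. They need not be compact or connected.

\subsection{Natural operations}

Fix a map $B\to BO(d)$.
The main cases are $B=BSO(d)$ and $B=\ast$.
An object of $\cS_{/B}$ is a space $K$ with a vector bundle $\xi$ of rank $d$ that has a $B$-structure.
Let $\cM$ be the $\infty$-category of manifolds with a $B$-structure on the tangent bundle.
Precisely, it is the pullback along $\cS_{/B}\to \cS_{/BO(d)}$ of the $\infty$-category of manifolds and spaces of open embeddings.

\begin{definition}
Let $X$ be a graph and let $F:\cS\to\cD(R)$ be a functor.
The complex $\Nat(X,F)$ of \emph{natural operations} is the mapping complex in $\Fun(\cM,\cD(R))$ from $M\mapsto C_*(M^X)$ to $M\mapsto F(M)$.
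We say that $F$ is \emph{bounded by $b$} if $H_q(F(K))=0$ for all graphs $K$ and all $q>b$.
\end{definition}

For a graph $Y$ put $F_Y(K)=C_*(K^Y)$.
If $Y$ is connected and $K$ is a graph, each component of $K^Y$ is aspherical, and its fundamental group is a subgroup of a free group.
Hence $F_Y$ is bounded by the number of components of $Y$.
Taking $B=BSO(d)$, $X=\sqcup_kS^1$ and $Y=\sqcup_\ell S^1$ gives $\Nat(X,F_Y)=\Nat(k,\ell)$.

\subsection{Diagrams}

The \emph{support} of an equivalence relation $P$ is the union of its classes with more than one element.
If the support is finite, the \emph{rank} of $P$ is $\rk P=\sum_\beta(|\beta|-1)$, where $\beta$ runs over the classes.
Note that $|\supp P|\le 2\rk P$.
We write $P\le Q$ if $P$ is contained in $Q$.
For a map $\varphi$, we write $\ker\varphi$ for the relation $\varphi(x)=\varphi(y)$.

Let $\Part(S)$ be the set of equivalence relations on a finite set $S$.
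A map $u:S\to S'$ sends $P$ to the relation $u_*P$ generated by its image.
This makes $\Part$ a functor, and $\rk u_*P\le \rk P$.

Orient the edges of a graph $X$ and regard it as a simplicial set $X_\bullet$.
Then $X_n$ consists of the vertices together with $n$ ordered points on each edge.
A face map merges two consecutive points on every edge, or merges the first or last point with the adjacent vertex.

\begin{definition}
A \emph{diagram} on $X$ is an equivalence relation with finite support on the points of $X$.
The \emph{space of diagrams} $\Db(X)$ is the realization of the simplicial set $\Part(X_\bullet)$.
The relations of rank at most $r$ form a subcomplex $\Db_r(X)$, and we put $D_r(X)=\Db_r(X)\smallsetminus \Db_{r-1}(X)$.
\end{definition}

\begin{prop}\label{cells}
The points of $\Db(X)$ correspond bijectively to diagrams on $X$.
The complex $\Db_r(X)$ is finite, of dimension at most $2r$.
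If $X$ is nonempty, sending $r$ pairs of points to the relation that they generate is a quotient map $X^{2r}\to\Db_r(X)$.
\end{prop}

\begin{proof}
A point $0\le t_1\le\dots\le t_n\le 1$ of $\Delta^n$ gives a map $X_n\to X$, along which we push forward a relation $P$.
The simplex $P$ is nondegenerate exactly when, for each $j$, the $j$-th point of some edge lies in $\supp P$.
In that case $n\le 2\rk P$.
Each diagram arises from exactly one nondegenerate simplex and one interior point of it, since the $t_j$ must be the edge coordinates of the non-vertex points of its support.
The last map is the realization of a surjection of simplicial sets.
\end{proof}

When $X$ is a union of circles, the $2r$-tuples of distinct points are dense in $X^{2r}$.
So $\Db_r(X)$ compactifies the space of ordinary chord diagrams.

\subsection{Coefficients}

A \emph{marking} of $X$ is a finite set $S$, a map $S\to X$, and a relation $P\in\Part(S)$.
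We denote it simply by $P$, and we also write $P$ for the set of classes.
Markings form an $\infty$-category, in which a morphism is a map $u:S\to S'$ in $\cS_{/X}$ with $u_*P=P'$.
Since $X=\colim X_\bullet$, each simplex of $\Part(X_\bullet)$ is a marking, functorially in the simplex.

Let $G_P$ be the homotopy pushout of $X\leftarrow S\to P$.
It is a graph.
For a simplex, it is equivalent to the quotient of $X$ by the diagram at any interior point.

For $(K,\xi)\in\cS_{/B}$, let $\nu_P$ be the vector bundle over $K^P$ whose fibre at $(y_\beta)_{\beta\in P}$ is
\[ \bigoplus_{\beta\in P}\ \xi_{y_\beta}\otimes(\RR^\beta/\RR).\]
It has rank $d\rk P$.
If $K$ is a manifold, it is the normal bundle of the diagonal $K^P\subset K^S$.
Let $\Th_P(K)$ be the Thom space of the pullback of $\nu_P$ to
\[ K^{G_P}=K^P\times_{K^S}K^X.\]
A morphism $P\to P'$ gives a map $K^{P'}\to K^P$ covered by a fibrewise injection $\nu_{P'}\to\nu_P$.
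Thus $\Th_P(K)$ is contravariant in $P$ and covariant in $K$.

\begin{definition}
Put $\cA(P)=\Hom_R\big(\rC_*\Th_P(B),F(G_P)\big)$.
This is a covariant functor of $P$.
The chain complex of $\Db(X)$ with coefficients in $\cA$ is
\[ C_*\big(\Db(X);\cA\big)=\colim_{[n]\in\Delta^{op}}\ \bigoplus_{P\in\Part(X_n)}\cA(P).\]
\end{definition}

For $B=BSO(d)$ the Thom isomorphism gives the formula for $\cA(P)$ stated in the introduction.
The structure maps are described by the next proposition.

\begin{prop}\label{euler}
Let $u:(S,P)\to(S',P')$ be a morphism of markings.
The homotopy pushout of $S'\leftarrow S\to P$ is a graph with one component $\Gamma_\beta$ for each $\beta\in P'$.
The map $G_P\to G_{P'}$ collapses these components, and over $K^{P'}$ we have
\[ \nu_P/\nu_{P'}\cong\bigoplus_{\beta\in P'}\xi_{y_\beta}\otimes H^1(\Gamma_\beta;\RR).\]
In particular, $\cA(P)\to\cA(P')$ is an equivalence if $\rk P=\rk P'$.
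\end{prop}

\begin{proof}
The first two assertions follow from the definitions.
Mayer--Vietoris gives an exact sequence
\[ 0\to \RR^{S'}/\RR^{P'}\to \RR^S/\RR^P\to \textstyle\bigoplus_\beta H^1(\Gamma_\beta;\RR)\to 0,\]
which is a direct sum of sequences indexed by $\beta\in P'$.
Tensor these with $\xi_{y_\beta}$.
If the ranks agree, every $\Gamma_\beta$ is a tree.
\end{proof}

So in the oriented case the Thom class of $\nu_P$ restricts to that of $\nu_{P'}$ multiplied by $\pm\prod_\beta e(\xi_{y_\beta})^{b_1(\Gamma_\beta)}$.
Degeneracies preserve rank.
Hence the skeletal filtration of $C_*(\Db(X);\cA)$ has one copy of $\cA(P)[n]$ for each $n$-cell $P$ of $\Db(X)$.

\section{The string topology construction}

\subsection{The collapse map}

Let $M$ be a manifold and let $P\in\Part(S)$.
Let $\Bl_P(M^S)$ be the oriented real blow-up of $M^S$ along $M^P$.
Its interior is $M^S\smallsetminus M^P$ and its boundary is the sphere bundle $\Sph(\nu_P)$.
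The square
\begin{equation}\label{blow}
\begin{CD}
\Sph(\nu_P) @>>> \Bl_P(M^S)\\
@VVV @VVV\\
M^P @>>> M^S
\end{CD}
\end{equation}
is a homotopy pushout.
It is a strict, continuous functor of $M$ with respect to open embeddings.
It is also strictly contravariant in $(S,P)$.
Indeed, for $u:S\to S'$ the map $M^{S'}\to M^S$ pulls $M^P$ back to $M^{u_*P}$ and is injective on normal spaces, so it lifts to the blow-ups.
This is why no tubular neighbourhoods or Thom cocycles have to be chosen.

Now let $P$ be a marking of $X$, and let $M\to K$ be a morphism of $\cS_{/B}$.
Pull \eqref{blow} back along $K^X\to K^S$.
The result is again a pushout, so its two vertical maps have the same cofibre.
The left cofibre is the Thom space of $\nu_P$ over $M^P\times_{K^S}K^X$, and it maps to $\Th_P(K)$.
We obtain a \emph{collapse map}
\begin{equation}\label{collapse}
c_P: C_*\big(M^S\times_{K^S}K^X\big)\longrightarrow \rC_*\Th_P(K),
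\end{equation}
natural in the marking and in the arrow $M\to K$.
For the identity arrow it is the usual Thom collapse $C_*(M^X)\to \rC_*\Th_P(M)$.

\subsection{The map $\ST$}

For a space $K$, regard $B\times K$ as a space over $B$ by projection.
Then $\Th_P(B\times K)=\Th_P(B)\wedge K^{G_P}_+$.
By the Yoneda lemma, $\cA(P)$ is therefore the complex of transformations
\[ a:\rC_*\Th_P(B\times K)\to F(K)\]
that are natural in $K\in\cS$.
Each $M\in\cM$ has a natural map $M\to B\times M$ over $B$.

\begin{definition}
Let $\cA(P)\to\Nat(X,F)$ be the map sending $a$ to the composite
\[ C_*(M^X)\xrightarrow{\ c_P\ }\rC_*\Th_P(M)\longrightarrow\rC_*\Th_P(B\times M)\xrightarrow{\ a\ }F(M).\]
These maps are natural in $P$.
The \emph{string topology construction} is the induced map
\[ \ST: C_*\big(\Db(X);\cA\big)\longrightarrow\Nat(X,F).\]
\end{definition}

\begin{example}
Let $B=BSO(d)$ and $F=F_Y$, and let $P$ have rank $r$.
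The Thom class and a map $y:Y\to G_P$ give a cycle in $\cA(P)$.
Its operation is
\[ C_*(M^X)\longrightarrow C_{*-rd}(M^{G_P})\longrightarrow C_{*-rd}(M^Y),\]
the umkehr map followed by restriction along $y$.
If $P$ joins the base points of two circles and $y$ runs around both, this is the loop product in the form given in \cite{CJ}.
A general coefficient also caps with a characteristic class of the pullback of $TM$ to $G_P$.
\end{example}

\begin{example}
Let $\Gamma$ be a string diagram of type $(g,k,\ell)$ in the sense of \cite{PR}.
It consists of $X=\sqcup_kS^1$ and $\chi=2g-2+k+\ell$ chords.
The $2\chi$ chord ends, grouped in pairs, form a marking $P$ with $G_P\simeq\Gamma$, and the output cycles give a map $y$.
The previous example is then the recipe of \cite{PR}, with a homotopy pullback in place of short geodesics.

The chords also generate a diagram on $X$, which does not change under slides.
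By Proposition \ref{cells} this gives a continuous map from $\overline{SD}(g,k,\ell)/\!\sim$ to $\Db_\chi(X)$.
By Proposition \ref{euler}, the operation of $\Gamma$ is the operation of this diagram with one Euler class inserted for each independent cycle of chords.
\end{example}

\section{$\ST$ is an equivalence}

\begin{theorem}\label{main}
Let $d\ge3$, let $B\to BO(d)$ be any map, let $X$ be a graph, and let $F$ be bounded.
Then $\ST: C_*(\Db(X);\cA)\to\Nat(X,F)$ is an equivalence.
\end{theorem}

Theorem A is a special case.
The proof has three parts.
We first rewrite $\Nat(X,F)$ as a complex of transformations $\Lambda_X\to F$, where $\Lambda_X$ is a functor on homotopy types of graphs.
Next we compute the analogous functor $\Lambda_S$ for a finite set of points of $X$; it is a sum of Thom spaces (Proposition \ref{finite}).
The main step is to show that $\Lambda_X$ is approximated by these functors with increasing connectivity (Proposition \ref{converge}).

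\subsection{Handlebodies}

We use a form of the Seifert--van Kampen theorem.

\begin{lemma}\label{svk}
Let $T$ be a topological space.
Let $j\mapsto E_j$ be a functor from a small category to spaces over $T$, with each $E_j\to T$ a local homeomorphism.
Suppose that for every $t\in T$ the category of pairs $(j,e)$, with $e\in E_j$ over $t$, is weakly contractible.
Then $\colim_jE_j\to T$ is an equivalence.
\end{lemma}

\begin{proof}
When the $E_j$ are open subsets of $T$, this is \cite[Theorem A.3.1]{Lu}.
In general, consider the category of pairs $(j,V)$, where $V\subset E_j$ is open and maps injectively to $T$.
For fixed $j$, the sets $V$ containing a given point form a cofiltered poset.
The special case then gives $\colim_{(j,V)}V\simeq\colim_jE_j$.
For the same reason, the subcategory of those $(j,V)$ whose image contains $t$ is weakly equivalent to the category of pairs $(j,e)$ over $t$.
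The special case now gives $\colim_{(j,V)}V\simeq T$.
\end{proof}

A \emph{handlebody} $H$ is the interior of a compact manifold $\bar H$ built from handles of index $0$ and $1$.
The restriction $\Emb(\bar H,M)\to\Emb(H,M)$ is an equivalence.
Let $\cH\subset\cM$ be the full subcategory of handlebodies.

\begin{lemma}\label{handle}
For each graph $A$, the functor $M\mapsto M^A$ on $\cM$ is the left Kan extension of its restriction to $\cH$.
\end{lemma}

\begin{proof}
The category $\cH_{/M}$ does not depend on $B$, so we may take $B=BO(d)$.
Let $C\subset M$ be the image of a map $A\to M$ that is smooth on each edge.
We claim that every open neighbourhood $O$ of $C$ contains a handlebody containing $C$.

Choose a compact codimension zero submanifold $O'\subset O$ with $C$ in its interior.
Choose a self-indexing Morse function $h:O'\to[0,d+1]$ with $\partial O'=h^{-1}(d+1)$.
The points that flow down to critical points of index at least $2$ form finitely many submanifolds of dimension at most $d-2$.
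By transversality, some diffeomorphism supported in the interior of $O'$ moves $C$ off these submanifolds.
The downward flow, cut off near $\partial O'$, then carries the image of $C$ into the handlebody $\{h<3/2\}$ in finite time.
The preimage of this handlebody under the two diffeomorphisms proves the claim.

Let $\mathcal U$ be the poset of open subsets of $M$ that are handlebodies.
By the claim, those that contain $C$ form a cofiltered poset.
Using collars, the same holds when $C$ is the image of an embedding of $\bar H$.
Lemma \ref{svk}, applied to spaces of embeddings and of edgewise smooth maps, gives
\[ \colim_{U\in\mathcal U}\Emb(H,U)\simeq\Emb(H,M),\qquad \colim_{U\in\mathcal U}U^A\simeq M^A.\]
The value of the Kan extension at $M$ is the coend of $\Emb(H,M)\times H^A$ over $H\in\cH$.
By the first equivalence it is $\colim_U U^A$, and by the second this is $M^A$.
\end{proof}

Let $\cG\subset\cS_{/B}$ be the full subcategory of objects whose underlying space is equivalent to a graph.
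The forgetful functor $\cH\to\cG$ is essentially surjective, because a bundle over a graph is determined by $w_1$ and we may use twisted $1$-handles.
For $K\in\cG$, let $\cH{\downarrow}K$ be the $\infty$-category of handlebodies $H$ with a morphism $H\to K$ in $\cG$.
Its morphisms are embeddings over $K$.
It too is independent of $B$.

\begin{definition}
For a map of spaces $A\to X$ and for $K\in\cG$, put
\[ \Lambda_A(K)=\colim_{(H\to K)\in\cH\downarrow K}C_*\big(H^A\times_{K^A}K^X\big).\]
This is contravariant in $A\in\cS_{/X}$ and covariant in $K$.
\end{definition}

The functor $\Lambda_X$ is the left Kan extension of $H\mapsto C_*(H^X)$ along $\cH\to\cG$.
Write $\Nat_\cG$ for mapping complexes in $\Fun(\cG,\cD(R))$.
Lemma \ref{handle} gives
\begin{equation}\label{kan}
\Nat(X,F)\simeq\Nat_\cG(\Lambda_X,F).
\end{equation}

\subsection{Finite sets}

\begin{prop}\label{finite}
Let $S$ be a finite set with a map to $X$.
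The collapse maps \eqref{collapse} induce an equivalence
\[ \Lambda_S(K)\longrightarrow\bigoplus_{P\in\Part(S)}\rC_*\Th_P(K).\]
\end{prop}

\begin{proof}
For a space $Z$ over $K^S$ put $c(Z)=C_*(Z\times_{K^S}K^X)$, and similarly for pairs.
The functor $c$ preserves colimits.
Given $H\to K$, let $W_r\subset H^S$ be the open set of maps $S\to H$ whose kernel has rank at most $r$.
The map $c_P$ factors through $c(H^S,H^S\smallsetminus H^P)$, and $W_r$ is disjoint from $H^P$ when $\rk P>r$.
So the collapse maps restrict, naturally in $H$, to a map of finite filtrations
\[ c(W_r)\longrightarrow\bigoplus_{\rk P\le r}\rC_*\Th_P(K).\]

The set $W_r\smallsetminus W_{r-1}$ is the disjoint union, over the relations $P$ of rank $r$, of the closed submanifolds $W_r\cap H^P=\Conf_P(H)$.
By excision, $c(W_r,W_{r-1})$ is the sum over these $P$ of the reduced chains on the Thom space of $\nu_P$ over $\Conf_P(H)\times_{K^S}K^X$.
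The map on the $r$-th graded piece is the sum of the maps induced by $\Conf_P(H)\to K^P$.
Forming this Thom space preserves colimits of spaces over $K^P$.
It therefore suffices to show that
\[ \colim_{\cH\downarrow K}\Conf_P(H)\longrightarrow K^P\]
is an equivalence.

We may take $B=BO(d)$.
Then $\Conf_P(H)\simeq\Emb(P\times\RR^d,H)_{hO(d)^P}$, and $P\times\RR^d$ is a handlebody.
Left Kan extension preserves corepresentable functors and homotopy orbits.
So the colimit is $\Map_\cG(P\times\RR^d,K)_{hO(d)^P}\simeq K^P$.
\end{proof}

\subsection{Real and virtual intersections}

Fix a handlebody $N$.
Let $\cE$ be the ordinary category whose objects are manifolds $U$ with a local diffeomorphism $U\to N$, and whose morphisms are open embeddings over $N$.
It is essentially small.

A \emph{lift} of a map $\varphi:C\to N$ is an object $U\in\cE$ with a map $f:C\to U$ over $N$.
Lifts form a category, and its morphisms preserve the relation $\ker f\le\ker\varphi$.
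We think of $\ker f$ as the set of self-intersections of $\varphi$ that are real, the others being virtual.

\begin{lemma}\label{lifts}
Let $C$ be a compact metric space, let $\varphi:C\to N$ be continuous, and let $Q\le\ker\varphi$ be a closed equivalence relation.
Suppose that $C/Q\to N$ is locally injective.
Then the category of lifts with kernel $Q$ is nonempty and cofiltered.
\end{lemma}

\begin{proof}
To construct a lift we may replace $C$ by $C/Q$.
Fix metrics on $C$ and $N$.
By compactness there is $\delta>0$ such that $\varphi(x)\ne\varphi(x')$ whenever $0<\operatorname{dist}(x,x')\le2\delta$.
There is then $\varepsilon>0$ such that the balls $B_x$ and $B_{x'}$ of radius $\varepsilon$ about $\varphi(x)$ and $\varphi(x')$ are disjoint whenever $\delta\le\operatorname{dist}(x,x')\le2\delta$.

Take the disjoint union of all the $B_x$, and glue $B_x$ to $B_{x'}$ along their intersection in $N$ whenever $\operatorname{dist}(x,x')<\delta$.
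The choice of $\varepsilon$ makes this relation transitive.
The quotient $U$ maps to $N$ by a local homeomorphism.
It is Hausdorff, because distinct points over one point of $N$ lie in balls that are not glued at all.
It is covered by countably many of the balls.
The map $f(x)=\varphi(x)\in B_x$ is an injective lift.

Let $(U,f)$ and $(U',f')$ be lifts with the same kernel.
The projections from the ordinary fibre product $U\times_NU'$ to $U$ and $U'$ are local diffeomorphisms.
They are injective on the compact set $(f,f')(C)$, hence on a neighbourhood of it.
This neighbourhood is a lift mapping to both.
Finally, two morphisms $(U,f)\to(U',f')$ agree on an open set containing $f(C)$.
\end{proof}

Let $T=N^X$, with the compact-open topology.
Let $A$ be a subgraph of a subdivision of $X$, and let $U\in\cE$.
Let $E_{A,U}$ be the space of pairs $(\varphi,f)$, where $\varphi\in T$ and $f:A\to U$ lifts $\varphi|_A$.
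Since $A$ is compact, $E_{A,U}\to T$ is a local homeomorphism.

\begin{lemma}\label{etale}
There is an equivalence $\Lambda_A(N)\simeq\colim_{U\in\cE}C_*(E_{A,U})$, natural in $A$.
\end{lemma}

\begin{proof}
Again take $B=BO(d)$, and write $\Bun(H,N)$ for the space of bundle maps $TH\to TN$.
The maps $\Emb(\bar H,U)\to\Imm(\bar H,N)$ are local homeomorphisms.
By Lemma \ref{lifts}, the injective lifts of an immersion form a cofiltered category.
So Lemma \ref{svk} gives $\colim_U\Emb(\bar H,U)\simeq\Imm(\bar H,N)$.
Since $\bar H$ has no closed component, the derivative $\Imm(\bar H,N)\to\Bun(H,N)$ is an equivalence \cite{Ph}.
Thus
\[ \colim_{U\in\cE}\Emb(-,U)\simeq\Bun(-,N)\]
as presheaves on $\cH$.

Take the coend of both sides with $H\mapsto H^A$.
By Lemma \ref{handle} we obtain
\[ \colim_{U\in\cE}U^A\simeq\colim_{\cH\downarrow N}H^A\]
over $N^A$, naturally in $A$.
Now pull back along the fibration $T\to N^A$ and take chains.
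\end{proof}

\subsection{General position}

Let $\sF$ be a presheaf of $R$-modules on $T$.
For a singular simplex $\sigma$ of $T$, let $\sF(\sigma)$ be the direct limit of $\sF(V)$ over the open sets $V$ containing the image of $\sigma$.
Put
\[ C_q(T;\sF)=\bigoplus_{\sigma:\Delta^q\to T}\sF(\sigma),\]
with the usual differential.
The functor $C_*(T;-)$ is exact and preserves direct sums.
We extend it to complexes of presheaves by taking total complexes.
Barycentric subdivision, and its chain homotopy to the identity, only involve precomposition with affine maps.
So both are defined on $C_*(T;\sF)$.

For a local homeomorphism $E\to T$, let $R[E]$ be the presheaf sending $V$ to the free module on the sections of $E$ over $V$.

\begin{lemma}\label{sections}
The natural map $C_*(T;R[E])\to C_*(E)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Two sections that agree on the image of $\sigma$ agree near it, so the map is injective.
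Its image is closed under affine precomposition.
The image contains every simplex lying in an open subset of $E$ that maps injectively to $T$.
By subdivision, the complex of these small simplices is quasi-isomorphic both to the image and to $C_*(E)$.
\end{proof}

Let $T_{<r}\subset T$ be the set of maps whose kernel is a diagram of rank less than $r$.

\begin{lemma}\label{generic}
If the stalks of $\sF$ vanish at all points of $T_{<r}$, then $C_*(T;\sF)$ is $r(d-2)$-connective.
\end{lemma}

\begin{proof}
Put $c=r(d-2)$.
Call a simplex $\sigma$ \emph{smooth} if its adjoint $\Delta^q\times X\to N$ is smooth on the product of $\Delta^q$ with each vertex and each closed edge.
Call it \emph{good} if it is smooth and has image in $T_{<r}$.
Good simplices are closed under affine precomposition.
They span subcomplexes $C'_*(T;\sF)\subset C_*(T;\sF)$ and $C'_*(V)\subset C_*(V)$, for $V\subset T$ open.

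The complex $C'_*(T;\sF)$ is acyclic.
Indeed, the coefficient of a good simplex vanishes near each point of its image.
So any chain becomes zero after enough subdivisions, while a cycle is homologous to its subdivisions.

It remains to show that $C_*(T;\sF)/C'_*(T;\sF)$ is $c$-connective.
We prove this for every presheaf.
The quotient is an exact functor of $\sF$ that preserves sums, and every presheaf has a left resolution by sums of presheaves $R[V]$ with $V\subset T$ open.
So it suffices to show that $C_*(V)/C'_*(V)$ is $c$-connective.

For this we deform all simplices of $V$ of dimension $q<c$ into good ones, compatibly with faces and leaving good simplices fixed.
By induction on $q$ and homotopy extension, we need only treat a simplex $\sigma$ whose proper faces are good, and move it relative to its boundary.
By Whitney approximation we may assume that $\sigma$ is smooth.

Embed $N$ in some $\RR^m$, with tubular retraction $\pi$.
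Let $\Pi$ be the finite-dimensional space of maps $X\to\RR^m$ that are polynomial of degree at most $2r+1$ on each edge.
The values of such a map at $2r$ distinct points can be prescribed freely.
Let $\rho$ be the product of the barycentric coordinates on $\Delta^q$.
For $w$ in a small ball $\Pi_0\subset\Pi$, the formula
\[ \sigma_w(t)(x)=\pi\big(\sigma(t)(x)+\rho(t)w(x)\big)\]
defines a smooth simplex of $V$, homotopic to $\sigma$ relative to the boundary.

If a map is not in $T_{<r}$, its kernel contains a diagram of rank $r$, supported on $s\le2r$ points.
Fix $s$, a relation $P$ of rank $r$ on $\{1,\dots,s\}$, and a vertex or open edge of $X$ for each index.
Let $Z$ be the manifold of $s$-tuples of distinct points in these cells.
The map
\[ \Pi_0\times\operatorname{int}\Delta^q\times Z\longrightarrow N^s,\qquad (w,t,x)\longmapsto\big(\sigma_w(t)(x_i)\big)_i,\]
is a submersion.
So the preimage of $N^P$ is a manifold of dimension at most
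\[ \dim\Pi+q+2r-rd<\dim\Pi,\]
and its projection to $\Pi_0$ has measure zero.
There were finitely many choices.
Hence $\sigma_w$ is good for almost every $w$.
\end{proof}

\subsection{Convergence}

The maps $X_n\to X$ give a coaugmented cosimplicial object $\Lambda_X\to\Lambda_{X_\bullet}$.

\begin{prop}\label{converge}
Let $n\ge1$ and $r=\lceil(n+1)/2\rceil$.
For every $K\in\cG$, the fibre of
\[ \Lambda_X(K)\longrightarrow\Tot_n\Lambda_{X_\bullet}(K)\]
is $r(d-2)$-connective.
\end{prop}

\begin{proof}
We may assume that $K=N$ is a handlebody.
The partial totalization $\Tot_n$ is the limit over the poset of nonempty subsets $I\subset[n]$ \cite[Lemma 1.2.4.17]{Lu}.
So the fibre in question is the total fibre of the cube $I\mapsto\Lambda_{X_I}(N)$, where $X_\varnothing$ means $X$.

We first replace the finite sets $X_I$ by subgraphs.
Choose $n+1$ open intervals with disjoint closures in $(0,1)$, numbered in order.
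Let $J_i\subset X$ be the union of the copies of the $i$-th interval in all the edges, and put
\[ A_I=X\smallsetminus\bigcup_{i\in I}J_i.\]
For $I\ne\varnothing$, the graph $A_I$ consists of a star about each vertex and $|I|-1$ intervals in each edge.
Thus $A_I\simeq\pi_0A_I=X_I$, naturally in $I$.
Both cubes $A_I$ and $X_I$ are colimit diagrams.
For the first this holds because the $A_{\{i\}}$ cover $X$, and for the second because $X_\bullet$ equals its $n$-skeleton.
So the two cubes are equivalent, and we may work with $I\mapsto\Lambda_{A_I}(N)$.

Let $\sL_I$ be the bar construction computing $\colim_{U\in\cE}R[E_{A_I,U}]$.
It is a nonnegatively graded complex of presheaves on $T$.
By Lemmas \ref{etale} and \ref{sections}, $\Lambda_{A_I}(N)\simeq C_*(T;\sL_I)$, naturally in $I$.
Let $\sL$ be the total fibre of the cube $I\mapsto\sL_I$.
It is a bounded below complex of presheaves, and we must show that $C_*(T;\sL)$ is $r(d-2)$-connective.

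Let $\varphi\in T$ be a map whose kernel has finite support.
The stalk of $\sL_I$ at $\varphi$ is the chain complex of the nerve of the category of lifts of $\varphi|_{A_I}$.
Lemma \ref{lifts} applies to every $Q\le\ker(\varphi|_{A_I})$.
So the homology of this stalk lies in degree zero, where it is free on symbols $[Q]$, one for each such $Q$.
The maps in the cube restrict relations.

By M\"obius inversion there is another basis $e_P$, indexed by the same finite poset, such that
\[ [Q]=\sum_{P\le Q}e_P.\]
A relation supported in $A_{I'}$ is contained in $Q$ exactly when it is contained in the restriction of $Q$ to $A_{I'}$.
Hence restriction to $A_{I'}$ sends $e_P$ to $e_P$ if $\supp P\subset A_{I'}$, and to zero otherwise.

The cube of stalks is therefore a direct sum of cubes indexed by $P\le\ker\varphi$.
The summand for $P$ equals $R$ at those $I$ with $\supp P\subset A_I$, and is zero elsewhere.
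If $\supp P$ misses some $J_i$, this summand is constant in the $i$-th direction and its total fibre is zero.
Otherwise it is concentrated at $I=\varnothing$, and its total fibre is $R$ in degree zero.
In the second case $|\supp P|\ge n+1$, so $\rk\ker\varphi\ge\rk P\ge r$.

It follows that the presheaf $H_0(\sL)$ has vanishing stalks on $T_{<r}$.
For $q\neq0$, the presheaf $H_q(\sL)$ has vanishing stalks on $T_{<r'}$ for every $r'$.
By Lemma \ref{generic}, $C_*(T;H_0(\sL))$ is $r(d-2)$-connective, and $C_*(T;H_q(\sL))$ is acyclic for $q\ne0$.
The spectral sequence of the double complex $C_*(T;\sL)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fibring $K^{G_P}$ over $B^{G_P}$ gives
\[ \rC_*\Th_P(K)\simeq\colim_{\zeta\in B^{G_P}}\ \rC_*\big(S^{\nu_P(\zeta)}\big)\otimes C_*\Map_\cG\big((G_P,\zeta),K\big).\]
So by the Yoneda lemma the natural map $\cA(P)\to\Nat_\cG(\rC_*\Th_P,F)$ is an equivalence.
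With Proposition \ref{finite} we obtain an equivalence of simplicial objects
\[ \bigoplus_{P\in\Part(X_\bullet)}\cA(P)\simeq\Nat_\cG(\Lambda_{X_\bullet},F).\]
The collapse \eqref{collapse} is natural in the arrow $H\to K$.
Hence the composite $\Lambda_X\to\Lambda_{X_n}\to\rC_*\Th_P$ is adjoint to the Thom collapse $C_*(H^X)\to\rC_*\Th_P(H)$, naturally in the simplex.
Under \eqref{kan}, the map $\ST$ is thus the colimit over $n$ of the maps
\[ \Nat_\cG(\Tot_n\Lambda_{X_\bullet},F)\longrightarrow\Nat_\cG(\Lambda_X,F).\]
Here we use that $\Tot_n$ is a finite limit.

The cofibre of the $n$-th map is $\Nat_\cG(\Phi_n,F)$, where $\Phi_n$ is the fibre in Proposition \ref{converge}.
Suppose that $F$ is bounded by $b$.
Then this cofibre has no homology above degree $b-(n+1)(d-2)/2$.
Since $d\ge3$, the colimit of the cofibres is zero.
\end{proof}

\begin{remark}
Any functor $F$ is the limit of its truncations $\tau_{\le b}F$, which are bounded.
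So in general $\Nat(X,F)$ is the limit of the corresponding complexes of diagrams.
This covers operations with values in $S^1$-equivariant chains.
\end{remark}

\section{The homology of the space of operations}

Theorem \ref{main} makes the homology of $\Nat(X,F)$ accessible.
Suppose, for instance, that $R$ is a field, $B=BSO(d)$ and $F=F_Y$.
The skeletal filtration gives a spectral sequence whose first page contains
\[ H^*\big(BSO(d)^{G_P}\big)\otimes H_*\big(G_P^{\,Y}\big),\]
shifted by $n-rd$, for each $n$-cell $P$ of rank $r$.
Its first differential is described by Proposition \ref{euler}.
Only finitely many cells matter in each degree.

\begin{cor}
If $F$ is bounded by $b$, the map
\[ H_q\big(\Db_r(X);\cA\big)\longrightarrow H_q\Nat(X,F)\]
is an isomorphism for $q>b-(r+1)(d-2)$.
In particular, every class in $H_q\Nat(k,\ell)$ is represented by diagrams with at most $(\ell-q)/(d-2)$ chords.
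\end{cor}

\begin{proof}
A cell $P$ of rank $s$ has dimension at most $2s$, and $\cA(P)$ has no homology above degree $b-sd$.
So the cells outside $\Db_r(X)$ contribute only in degrees at most $b-(r+1)(d-2)$.
\end{proof}

For framed manifolds the Euler classes vanish, and rationally the strata contribute independently.
Let $V_P=\RR^S/\RR^P$.
By Proposition \ref{euler}, both the orientation module $\mathfrak o$ of $V_P$ and the complex $F(G_P)$ are locally constant on $D_r(X)$.
We write $H^{BM}_*$ for Borel--Moore homology, which is computed by the cells of $\Db_r(X)$ not in $\Db_{r-1}(X)$.

\begin{theorem}
Let $B=\ast$ and $R=\QQ$.
For all graphs $X$ and $Y$,
\[ H_q\Nat(X,F_Y)\cong\bigoplus_{r\ge0}H^{BM}_{q+rd}\Big(D_r(X);\ \mathfrak o^{\otimes d}\otimes C_*\big((X/P)^Y\big)\Big).\]
\end{theorem}

\begin{proof}
Here $\cA(P)=\rC^*(S^{\RR^d\otimes V_P})\otimes F_Y(G_P)$, and the right side is the homology of the graded object associated with the rank filtration.
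We must show that the connecting maps of this filtration vanish.
This can be checked after tensoring with $\CC$.
It then suffices to split the functor $\cA$ as a sum of functors, each supported on markings of a single rank.
Since $\RR^d=\CC\oplus\RR^{d-2}$, it is enough to split the tensor factor $\rC^*(S^{\CC\otimes V_P};\CC)$.

For a complex vector space $W$ of dimension $r$, let $\Omega(W)$ be the $U(1)$-invariant part of the complex-valued de Rham complex of the pair $(W,W\smallsetminus0)$.
It models $\rC^*(S^W;\CC)$, naturally for linear injections.
Let $\Omega'(W)$ be the subcomplex of forms of type $(r,*)$.
By Dolbeault's theorem, its cohomology is the invariant part of the local cohomology at $0$ of the sheaf of holomorphic $r$-forms.
This is spanned by the class of $dz_1\cdots dz_r/z_1\cdots z_r$, which has nonzero residue.
So $\Omega'(W)\to\Omega(W)$ is a quasi-isomorphism.
Forms of type $(r,*)$ restrict to zero on every proper complex subspace.
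Hence $\Omega'$ is a subfunctor of $\Omega$, and it splits according to dimension.
\end{proof}

\begin{example}
For a union of circles, $D_1(X)$ consists of a torus for each pair of circles and an open M\"obius band for each circle.
The loop product lies over a point of a torus.
The chords from the base point of a circle to a variable point form a properly embedded arc in a M\"obius band, and this is the family used to define the coproduct.
At both ends of the arc the rank drops, and in the oriented case Proposition \ref{euler} produces an Euler class.

Now take $X=S^1$ and $Y=\varnothing$, so that operations are natural cohomology classes on $LM$.
On the M\"obius band $\mathfrak o$ is the orientation system.
So for framed manifolds and rational coefficients, rank one contributes nothing if $d$ is even.
If $d$ is odd, it contributes one class in each of the cohomological degrees $d-2$ and $d-1$.
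\end{example}

\section{String topology and smooth structures}

In this section $B=BSO(d)$ and $R=\ZZ$.
Give $\Fun(\cM,\cD(\ZZ))$ the pointwise tensor product.
The full subcategory on the functors $C_*(L-)^{\otimes k}$, for $k\ge0$, is a $\ZZ$-linear symmetric monoidal $\infty$-category.
It is the prop whose mapping complexes are computed by Theorem A.
Let $\cP$ be its closure under shifts, cones and retracts.
An algebra over the prop extends uniquely to an exact functor on $\cP$.

\begin{definition}
The \emph{string topology algebra} of $M$ is the $\ZZ$-linear symmetric monoidal functor $\mathrm{ev}_M:\cP\to\cD(\ZZ)$ given by evaluation at $M$.
\end{definition}

An oriented diffeomorphism clearly induces an equivalence of these algebras.
For the converse, we extract a homotopy equivalence from an equivalence of algebras, and show that its normal invariant vanishes at every prime.
In the next two subsections $M$ and $M'$ are closed, simply connected and oriented, and $\alpha:\mathrm{ev}_M\simeq\mathrm{ev}_{M'}$ is an equivalence.

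\subsection{Recovering spaces from the algebra}

Call a functor $Z:\cM\to\cS$ \emph{visible} if $C_*Z$ lies in $\cP$ and the spaces $Z(M)$ and $Z(M')$ are connected, nilpotent and of finite type.

\begin{lemma}\label{visible}
The functors sending $N$ to $N$, to $\Emb(\RR^d,N)$ and to $\Emb(\RR^d\sqcup\RR^d,N)$ are visible. Here embeddings preserve orientation.
\end{lemma}

\begin{proof}
The space $N$ is a natural retract of $LN$, so $C_*(N)$ and $C_*(N\times N)$ lie in $\cP$.
By \eqref{blow} and the Thom isomorphism, the cofibre of $C_*\Conf_2(N)\to C_*(N\times N)$ is naturally $C_*(N)[d]$.
So $C_*\Conf_2(N)$ lies in $\cP$.

The two embedding spaces are the homotopy fibres of natural maps
\[ N\to BSO(d),\qquad \Conf_2(N)\to BSO(d)^2.\]
Let $\Gamma$ be $SO(d)$ or $SO(d)^2$.
The chains on the fibres of $E\Gamma\to B\Gamma$ form a local system of complexes on $B\Gamma$.
Its Postnikov filtration is finite.
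Since $B\Gamma$ is simply connected, the layers are the constant systems $H_q(\Gamma)[q]$, and these are perfect complexes.
Thus the chains on each embedding space have a natural finite filtration with layers in $\cP$.

Finally, $\Conf_2(M)$ and $\Conf_2(M')$ are simply connected because $d\ge3$.
The fibre of a map between simply connected spaces of finite type is connected, nilpotent and of finite type.
\end{proof}

We use two theorems of Mandell about connected nilpotent spaces $Z$ and $Z'$ of finite type.
\begin{enumerate}
\item[(M1)] The natural map from $Z$ to the space of $E_\infty$-algebra maps $C^*(Z;\ZZ)\to\overline{\mathbb F}_p$ is the $p$-completion \cite{M1}.
\item[(M2)] For each $E_\infty$-algebra map $a:C^*(Z';\ZZ)\to C^*(Z;\ZZ)$ there is a map $f:Z\to Z'$ such that $f^*$ and $a$ agree on cohomology, and are homotopic as $E_\infty$-algebra maps after extending scalars to $\overline{\mathbb F}_p$, for every $p$. This is \cite[Theorem A]{M2}, together with the last corollary of \cite[\S1]{M2} applied to $a$ and $f^*$.
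\end{enumerate}

\begin{prop}\label{spaces}
For each prime $p$, the equivalence $\alpha$ induces equivalences $\alpha_p:Z(M)^\wedge_p\simeq Z(M')^\wedge_p$, coherently natural in the visible functor $Z$.
There is a homotopy equivalence $f:M\to M'$ whose $p$-completion is homotopic to $\alpha_p$ for every $p$.
\end{prop}

\begin{proof}
The diagonal makes $C_*Z$ an $E_\infty$-coalgebra in $\Fun(\cM,\cD(\ZZ))$, functorially in $Z$.
As $\cP$ is a full symmetric monoidal subcategory, it is an $E_\infty$-coalgebra in $\cP$.
So $\alpha$ gives equivalences of $E_\infty$-coalgebras $C_*Z(M)\simeq C_*Z(M')$, natural in $Z$.
Dualize and apply (M1).
Then apply (M2) to the functor $Z(N)=N$.
The resulting map is a cohomology isomorphism of simply connected finite complexes, hence a homotopy equivalence.
\end{proof}

\subsection{The normal invariant}

Let $\gamma_M\in\pi_0(M^{-TM})$ be the class of the Pontryagin--Thom collapse.
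The proof of the next proposition is a $p$-adic form of an argument of \cite{KKM}.
Recall that a map to $BSO^\wedge_p$ determines, through the $J$-homomorphism, a fibration with fibre the $p$-complete sphere spectrum. It therefore has a $p$-complete Thom spectrum.

\begin{prop}\label{atiyah}
For each prime $p$ there is a homotopy between $TM$ and $f^*TM'$, as maps $M\to BSO^\wedge_p$, such that the induced map
\[ (M^{-TM})^\wedge_p\longrightarrow (M'^{\,-TM'})^\wedge_p\]
sends $\gamma_M$ to $\gamma_{M'}$.
\end{prop}

\begin{proof}
Let $E$ be a presheaf of spaces on the full subcategory of $\cM$ with objects $\RR^d$ and $\RR^d\sqcup\RR^d$.
Put
\[ |E|=E(\RR^d)_{hSO(d)},\qquad \Conf(E)=E(\RR^d\sqcup\RR^d)_{hSO(d)^2}.\]
The space $|E|$ carries an oriented vector bundle $\xi$ of rank $d$.
Restriction to the two summands gives a map $\Conf(E)\to|E|\times|E|$.
For $E_N=\Emb(-,N)$, these are the bundle $TN$ over $N$ and the inclusion $\Conf_2(N)\subset N\times N$.

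A point of $E(\RR^d)$ is a map $E_{\RR^d}\to E$.
It therefore gives a map from the arrow $\Conf_2(\RR^d)\to\RR^d\times\RR^d$ to the arrow $\Conf(E)\to|E|\times|E|$.
The first arrow is $SO(d)$-equivariantly equivalent to $S^{d-1}\to\ast$.
Taking orbits gives a square, natural in $E$,
\[
\begin{CD}
\Sph(\xi) @>>> \Conf(E)\\
@VVV @VVV\\
|E| @>{\mathrm{diag}}>> |E|\times|E|.
\end{CD}
\]
For $E_N$ this is the pushout given by a tubular neighbourhood of the diagonal.

Pull $-\xi$ back from the first factor and form Thom spectra throughout the square.
The left vertical map then has cofibre $\Sigma^\infty|E|_+$.
Let $\Xi(E)$ be the cofibre of the right vertical map.
We get a natural zigzag
\begin{equation}\label{zigzag}
|E|^{-\xi}\wedge|E|_+\longrightarrow\Xi(E)\longleftarrow\Sigma^\infty|E|_+\longrightarrow\mathbb S.
\end{equation}
For $E=E_M$ the backward map is an equivalence, and the composite is the Atiyah duality pairing \cite{At}.
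It identifies $M^{-TM}$ with the dual of $M_+$, and it identifies $\gamma_M$ with the augmentation $\Sigma^\infty M_+\to\mathbb S$.
The same holds for $M'$.

By Lemma \ref{visible} and Proposition \ref{spaces}, $E_M$ and $E_{M'}$ have a common objectwise $p$-completion $\hat E$.
The maps $E_M\to\hat E\leftarrow E_{M'}$ are objectwise mod $p$ homology isomorphisms.
They remain so after taking homotopy orbits and Thom spectra.
All the spectra in \eqref{zigzag} are bounded below, so the three zigzags become equivalent after $p$-completion.
The images of $\gamma_M$ and $\gamma_{M'}$ in $\pi_0(|\hat E|^{-\xi})^\wedge_p$ are both dual to the augmentation.
Hence they are equal.

Use $\alpha_p$ to identify $M^\wedge_p$ and $(M')^\wedge_p$ with a single space $W$, and let $i$ and $i'$ be the completion maps.
Evaluation at the origin is a natural $SO(d)$-invariant map $\Emb(\RR^d,N)\to N$.
By the naturality of $\alpha_p$, it induces a map $|\hat E|\to W$ that restricts to $i$ on $M$ and to $i'$ on $M'$.
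This map is a mod $p$ homology isomorphism.
So the map $|\hat E|\to BSO^\wedge_p$ given by $\xi$ extends to a map $\eta:W\to BSO^\wedge_p$.

We now have homotopies $\eta i\simeq TM$ and $\eta i'\simeq TM'$.
They identify both completed Thom spectra with that of $-\eta$, and under these identifications $\gamma_M$ and $\gamma_{M'}$ agree.
Proposition \ref{spaces} provides a homotopy $i\simeq i'f$.
The composite $TM\simeq\eta i\simeq\eta i'f\simeq f^*TM'$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem B(1)]
Taking Hurewicz images in Proposition \ref{atiyah} shows that $f$ has degree one.

We recall the definition of the normal invariant \cite{Br,Wall}.
Let $\zeta$ be a parametrized spectrum over $M$.
By Atiyah duality, $u\mapsto u_*\gamma_M$ is a bijection from homotopy classes of fibrewise maps $u:S^{-TM}\to\zeta$ to $\pi_0(\colim_M\zeta)$.
In particular there is a unique class $u:S^{-TM}\to f^*S^{-TM'}$ carrying $\gamma_M$ to $\gamma_{M'}$.
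It is an equivalence, by the uniqueness of the Spivak fibration.
The stable bundle $TM-f^*TM'$, with the spherical trivialization given by $u$, defines a class in $[M,G/O]$.
Up to sign, this is the pullback along $f$ of the normal invariant of $f$.

The homotopy of Proposition \ref{atiyah} trivializes $TM-f^*TM'$ in $BSO^\wedge_p$.
It induces a map from $S^{-TM}$ to the fibrewise $p$-completion $\zeta$ of $f^*S^{-TM'}$, and this map carries $\gamma_M$ to $\gamma_{M'}$.
Since $M$ is a finite complex, $\colim_M\zeta\simeq(M'^{\,-TM'})^\wedge_p$.
By the bijection above, the map is homotopic to the completion of $u$.
This says that our class vanishes in $[M,(G/O)^\wedge_p]$, since $(G/O)^\wedge_p$ is the fibre of $BSO^\wedge_p\to BSG^\wedge_p$.

The space $G/O$ is a simply connected infinite loop space of finite type.
So $[M,G/O]$ is a finitely generated abelian group, and $[M,(G/O)^\wedge_p]$ is its $p$-completion.
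As $p$ was arbitrary, the normal invariant of $f$ is zero.

For $d\ge5$, the Browder--Novikov theorem \cite{Br,Wall} says that a homotopy equivalence of closed simply connected manifolds with trivial normal invariant is homotopic to a composite $M\to M'\#\Sigma\to M'$.
Here the first map is a diffeomorphism, the second is the collapse, and $\Sigma\in bP_{d+1}$.
Since $f$ has degree one, the diffeomorphism preserves orientation.
\end{proof}

\subsection{Dimension four}

\begin{proof}[Proof of Theorem B(2)]
If the algebras are equivalent, then $M\simeq M'$ by Proposition \ref{spaces}.
Homotopy equivalent closed simply connected smooth $4$-manifolds are homeomorphic \cite{Fr}.

Conversely, suppose that $M$ and $M'$ are homeomorphic.
Knudsen and Kupers show that $\Emb(-,M)$ and $\Emb(-,M')$ are then equivalent as presheaves on the $\infty$-category of finite disjoint unions of unoriented discs \cite[Theorem B and the paragraph following it]{KK}.
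By the convergence theorem of Goodwillie, Klein and Weiss \cite{GW,GK}, if $H$ has only handles of index at most $d-3$, then $\Emb(H,N)$ is the space of maps between the disc presheaves of $H$ and $N$.
For $d=4$ this applies to every handlebody.
So $M$ and $M'$ define equivalent presheaves on unoriented handlebodies.

By Lemma \ref{handle} with $A$ a point, this equivalence induces an equivalence $M\simeq M'$ over $BO(4)$.
Orient $M'$ compatibly.
Then $M$ and $M'$ define equivalent presheaves on the category $\cH$ of oriented handlebodies.

Let $\cM'$ be the full subcategory of presheaves on $\cH$ spanned by the image of the restricted Yoneda functor $y$ on $\cM$.
Taking the colimit of underlying spaces gives a functor $\cM'\to\cS$, and by Lemma \ref{handle} it sends $yN$ to $N$.
So the functors $C_*(L-)^{\otimes k}$ extend to $\cM'$.
Let $\cP'$ be the closure of these extensions under shifts, cones and retracts.

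We have $\cH_{/yN}=\cH_{/N}$.
Hence, by Lemma \ref{handle}, the generators of $\cP$ and of $\cP'$ are all left Kan extended from $\cH$.
Mapping complexes in both categories can thus be computed on $\cH$.
It follows that $y^*:\cP'\to\cP$ is a $\ZZ$-linear symmetric monoidal equivalence.
It identifies $\mathrm{ev}_N$ with evaluation at $yN$.
Since $yM\simeq yM'$, we conclude that $\mathrm{ev}_M\simeq\mathrm{ev}_{M'}$.
\end{proof}

\end{document}
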